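# Generic power-law growth of Sobolev norms for the periodic Schrödinger–KdV system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger–KdV system on the circle when its conservation laws bound the $H^1\times H^1$ norm. For $3/2<k<2$ we prove that a Baire-generic solution in $H^k\times H^{k-1/2}$, with mean-zero long wave, has unbounded norm. The growth is at least a power of $t$ along a sequence of times.

## 1. Introduction

On $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider
$$iu_t+u_{xx}=\alpha uv+\beta|u|^2u,\qquad v_t+v_{xxx}+vv_x=\gamma(|u|^2)_x, \tag{1}$$
where $v,\alpha,\beta,\gamma$ are real and $\alpha\gamma>0$. This is a standard non-integrable model of interacting short and long waves. Arbieto, Corcho and Matheus [1] proved that its solutions in $H^1\times H^1$ are global and bounded. The mean of $v$ is conserved, and we work in
$$\mathcal H^k=\Big\{(u,v)\in H^k\times H^{k-1/2}:\ \int v\,dx=0\Big\}.$$
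This is the scale used for (1) by Tsutsumi [16]. It is also the usual Sobolev scale in the canonical variables $(u,|\partial_x|^{-1/2}v)$.

Bourgain [6] asked whether Sobolev norms above the energy level can be unbounded for periodic nonlinear dispersive equations, and how fast they can grow. For the cubic Schrödinger equation (NLS) he conjectured an $O(t^\varepsilon)$ bound. The best previous results that I know are the following.

- **Large finite growth.** This was proved for the cubic NLS on $\mathbb T^2$ by Colliander–Keel–Staffilani–Takaoka–Tao [9], and with time estimates by Guardia–Kaloshin [11]. For quasilinear equations on $\mathbb T$, see [14].
- **Unbounded orbits.** These were constructed for modified equations by Bourgain [5] and Hani [12], and for NLS on $\mathbb R\times\mathbb T^2$ in [13]. Chen [7] recently constructed them for the cubic NLS on $\mathbb T^2$. The rate he obtains, $\exp(c\sqrt{\log t/\log\log t})$, is slower than every power of $t$.
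- **Fast or generic growth without dispersion.** Chen [8] found particular exponentially growing solutions of the half-wave equation. Generic growth holds for the integrable Szegő equation (Gérard–Grellier [10]) and for the two-dimensional Euler equation (Alazard–Said [2]).

We answer the question of unbounded orbits for (1), and show that the analogue of the $t^\varepsilon$ bound fails generically.

**Theorem 1.** *Let $3/2<k<2$. There is $\theta=\theta(k)>0$ such that, for all $\beta\in\mathbb R$ and $\alpha\gamma>0$, the data whose solutions satisfy*
$$\limsup_{t\to+\infty}\ t^{-\theta}\,\|(u,v)(t)\|_{\mathcal H^k}=\infty$$
*form a dense $G_\delta$ subset of $\mathcal H^k$.*

To my knowledge, no unbounded orbit of (1) was known. I also know of no earlier proof of power-law growth, or of generic unboundedness, for a standard autonomous equation on a torus with superlinear dispersion.

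The theorem concerns data of finite regularity, and $\theta$ is not optimized. The proof uses both the period $2\pi$ and the zero mean. It does not decide Bourgain's conjecture for NLS.

Theorem 1 follows from a quantitative instability statement.

**Theorem 2.** *Let $3/2<k<2$. There is an integer $A=A(k)$ with the following property. For every trigonometric polynomial $(u_*,v_*)\in\mathcal H^k$ there is $C$ such that, for all large integers $K$, some solution satisfies*
$$\|(u,v)(0)-(u_*,v_*)\|_{\mathcal H^k}\le C/K,\qquad \sup_{0\le t\le K^{3A}}\|(u,v)(t)\|_{\mathcal H^k}>K.$$

*Proof of Theorem 1.* Put $\theta=1/(4A)$. Let $\mathcal O_r$ be the set of data for which $\|(u,v)(t)\|_{\mathcal H^k}>r(1+t)^\theta$ at some $t\ge0$. It is open by continuity of the flow (§2.1), and dense by Theorem 2. The set in Theorem 1 is $\bigcap_{r\in\mathbb N}\mathcal O_r$. ∎

**The idea.** The interaction of a KdV mode $j$ with the Schrödinger modes $p-j$ and $p$ has resonance function
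$$\Phi(p,j)=p^2-(p-j)^2+j^3=j(2p-j+j^2).$$
The key observation of [1] is that $\Phi$ vanishes on integer triads with $|p|\approx j^2/2$. There, single triads are counterexamples to bilinear estimates. We use the fact that they link into an infinite chain. With $p_n=-n(n+1)/2$,
$$\Phi(p_n,j)=j(j-n-1)(j+n), \tag{2}$$
so the KdV mode $n$ couples $p_{n-1}$ to $p_n$. A small long wave can therefore carry a packet of short waves along the chain.

Most of the work is to show that this transport survives on an *arbitrary* background whose norm stays below $K$. For this we use normal forms and a version of the counting argument of [1].

The use of Baire's theorem in this subject is due to Hani [12]. Deriving an effective linear equation from the assumption that no growth occurs is a strategy of [14]. The transformation in §3 is modelled on Tao's gauge transform [15] and on the KdV normal form of [3].

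## 2. Set-up

Put
$$s=k-\tfrac12\in(1,\tfrac32),\qquad \kappa=\min\{s-1,\ \tfrac32-s,\ \tfrac1{300}\}.$$
We write $f_j$ for spatial Fourier coefficients, $\langle f\rangle=f_0$ and $f^\circ=f-\langle f\rangle$. The mean-zero primitive of $f^\circ$ is $\partial^{-1}f$, and $P_{>M}$ projects onto $|j|>M$. Set
$$\mathcal S=i\partial_t+\partial_x^2,\quad \mathcal A=\partial_t+\partial_x^3,\quad \rho=|u|^2,\quad J=\operatorname{Im}(\bar uu_x),\quad Q=\partial^{-1}v,\quad \Gamma=\partial^{-1}(v\rho_x).$$
The mass $\langle\rho\rangle$ is conserved. After multiplying $u$ by $e^{2i\beta\langle\rho\rangle t}$,
$$\mathcal Su=Vu,\quad V=\alpha v+\beta(\rho-2\langle\rho\rangle),\qquad \mathcal AQ=-\tfrac12(v^2)^\circ+\gamma\rho^\circ,\qquad \rho_t=-2J_x. \tag{3}$$

### 2.1. Quoted results

Let $\hat f(j,\tau)$ be the space-time Fourier transform. The *modulation* is $\tau+j^2$ for Schrödinger waves ($\tau-j^2$ for their conjugates) and $\tau-j^3$ for all other functions. The spaces $X^{\sigma,a}$ (Schrödinger) and $Y^{\sigma,a}$ (Airy) have norm
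$$\|(1+|j|)^\sigma(1+|\text{modulation}|)^a\hat f\|_{\ell^2L^2}.$$
Let $\|f\|_{\mathbb A^\sigma}=\|(1+|j|)^\sigma\hat f\|_{\ell^2_jL^1_\tau}$. This is an algebra norm for $\sigma>1/2$. Put $\tilde X^\sigma=X^{\sigma,1/2}\cap\mathbb A^\sigma$ and $\tilde Y^\sigma=Y^{\sigma,1/2}\cap\mathbb A^\sigma$.

From Bourgain [4] we use the space-time embeddings
$$X^{0,3/8}\subset L^4,\qquad Y^{0,1/3}\subset L^4,\qquad Y^{\varepsilon,1/2+\varepsilon}\subset L^6\quad(\varepsilon>0).$$

From [1] we use the global $H^1\times H^1$ bound and the following bounds on Duhamel integrals. They hold on short time intervals and gain a positive power of the length.

- The term $uv$ maps $\tilde X^\sigma\times\tilde Y^{\sigma'}$ to $\tilde X^\sigma$ if $\sigma'\ge0$ and $0\le\sigma\le\sigma'+3/2$.
- The term $(u_1\bar u_2)_x$ maps $\tilde X^{\sigma'}\times\tilde X^{\sigma'}$ to $\tilde Y^\sigma$ if $0\le\sigma\le\min\{4\sigma'-1,\sigma'+1/2\}$.
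- The cubic term and the mean-zero KdV term are bounded at every nonnegative regularity.

Take $\sigma'=1$, and apply the Leibniz rule to the last two terms. The resulting estimates in $\tilde X^k\times\tilde Y^s$ are linear in that norm, so the local existence time depends only on the $H^1\times H^1$ norm. Hence (1) has a continuous global flow on $\mathcal H^k$. By the Leibniz rule again, it preserves smoothness. Moreover, for each $\chi\in C_c^\infty(\mathbb R)$,
$$\|\chi(\cdot-t_0)u\|_{\tilde X^k}+\|\chi(\cdot-t_0)v\|_{\tilde Y^s}\le C\|(u,v)(t_0)\|_{\mathcal H^k}, \tag{4}$$
uniformly in $t_0$ and for data in bounded subsets of $H^1\times H^1$.

### 2.2. The initial data

Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$. Define
$$N=K^A,\quad L=KN,\quad b=K^{-1}L^{-s-1/2},\quad T=\frac{L/5-5N}{2b},\quad \omega=N^{-\kappa/2},$$
$$w=\frac b\alpha\sum_{N\le|n|\le L}e^{inx},\qquad \phi_n^0=(-i)^n\,\eta\Big(\frac{n/N-5}{\omega}\Big).$$
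Our data are
$$u(0)=u_*+\frac{N^{-2k}}{K\|\phi^0\|_{\ell^2}}\sum_n\phi^0_ne^{ip_nx},\qquad v(0)=v_*+w-\tfrac13(\partial^{-1}v_*)(\partial^{-1}w). \tag{5}$$
They lie within $C/K$ of $(u_*,v_*)$ in $\mathcal H^k$. Since $s<3/2$, we have $T\le N^3$ when $A$ is large. To prove Theorem 2, we **assume for contradiction** that
$$\|(u,v)(t)\|_{\mathcal H^k}\le K\qquad(0\le t\le T). \tag{6}$$

### 2.3. Conventions

**Constants.** The notation $X\lesssim Y$, or $X=O(Y)$, means $|X|\le CK^{C'}Y$. Here $C$ is independent of $K$ and of time, and $C'$ depends only on $k$. We choose $A$ large in terms of the finitely many exponents $C'$ that occur, and then take $K$ large. Thus each negative power of $N$ used below beats these losses. Note that $T\lesssim N^{s+3/2}$.

**Localization.** Fix $t_0\in[0,T]$ and put $I=(t_0-1,t_0+1)$. In space-time norms, functions are tacitly multiplied by fixed smooth cutoffs equal to $1$ on $I$. We sometimes divide an equation by its symbol where the modulation is $\gtrsim N^2$. Derivatives of the cutoff then reproduce the same unknown, with another cutoff and an extra factor $O(N^{-2})$. Since (4) holds for every cutoff, iteration absorbs these terms in the stated errors. We do not display them.

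**Majorants.** The norms in (4) depend only on $|\hat f|$. Accordingly, $\|f\|_q$ denotes the space-time $L^q$ norm of the function with Fourier transform $|\hat f|$. We may therefore restrict a multilinear expression to any set of frequencies before applying Hölder's inequality.

By (3), (4), (6) and the $L^4$ embeddings, for $M\ge1$, $a\in\{0,1\}$ and $q\in\{2,4\}$,
$$\begin{gathered}
\|P_{>M}\partial_x^av\|_q\lesssim M^{a-s},\qquad \|P_{>M}\partial_x^a(u,\rho)\|_q\lesssim M^{a-k},\\
\|P_{>M}v\|_\infty\lesssim M^{1/2-s},\qquad \|P_{>M}(u,\rho)\|_\infty\lesssim M^{-s},\\
\|(u_x,\rho_x,J)\|_\infty+\|\mathcal Su\|_{L^2H^s}+\|\mathcal Av\|_{L^2H^{s-1}}\lesssim1 .
\end{gathered} \tag{7}$$
Interpolation bounds $v$ in $Y^{s-2\varepsilon,1/2+\varepsilon}$. Taking $3\varepsilon=1/A$ gives
$$\|v_x\|_6\lesssim1,\qquad \|P_{>N/4}v_x\|_6\lesssim N^{1-s}. \tag{8}$$

### 2.4. Two tools

Let $\mathcal C=\mathbb A^s\cap L^2H^s\cap Y^{0,1/2}$.

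**Lemma 3.** *The maps $(f,g)\mapsto fg$ and $(f,g)\mapsto\partial^{-1}(fg_x)$ are bounded from $\mathcal C\times\mathcal C$ to $\mathcal C$. The functions $u,\bar u,v,\rho,Q,\mathcal AQ,\Gamma$ are $O(1)$ in $\mathcal C$.*

*Proof.* For $j=j_1+j_2$, the Airy modulation of the output is the sum of those of the inputs minus $3jj_1j_2$. We have $|jj_1j_2|^{1/2}\le2\max|j_i|\,\min|j_i|^{1/2}$. Also $(1+|j|)^{1/2}\hat f\in\ell^1L^1$, because $s>1$. This proves the product bound.

The second map has symbol $j_2/j$, so only the region $0<|j|\le|j_2|/2$ is new. There $|j_1|\sim|j_2|$. The inequality $|j|^{s-1}|j_2|\le|j_2|^s$ handles the first two norms. For the third norm, the weight is at most a constant times
$$|j|^{-1}|j_2|(1+|\tau_1-j_1^3|)^{1/2}+|j|^{-1}|j_1|(1+|\tau_2-j_2^3|)^{1/2}+|j|^{3/2-2s}|j_1|^s|j_2|^s.$$
Apply Young's inequality in $\tau$ and Cauchy–Schwarz in $j_1$. The remaining powers of $j$ are square summable.

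Finally, $u,\bar u\in Y^{0,1/2}$ because $k>3/2$. The other assertions follow. ∎

For a function of time, define the weak norm
$$\|F\|_*=\sup\Big\{\Big|\int F\psi\Big|:\ \psi\in C_c^\infty(I),\ \|\psi\|_{H^{100}}\le1\Big\}.$$

**Lemma 4.** *Suppose that, for some $M>0$, a sequence of functions $F_n(t)$ satisfies*
$$N\|F_n\|_*+\|\hat F_n\|_{L^2(|\lambda|\le M)}+N^{1/2}\|\hat F_n/\lambda\|_{L^1(|\lambda|>M)}=O(X)\quad\text{in }\ell^2_n.$$
*Then $\sup_{t,t'\in I}|\int_{t'}^tF_n|=O(XN^{-\kappa})$ in $\ell^2_n$.*

*Proof.* Smooth the indicator of $[t',t]$ from inside at scale $\delta$. This writes it as $\psi+\psi_1$, where $\psi\in C_c^\infty(I)$ and
$$\|\psi\|_{H^{100}}\le C\delta^{-100},\qquad \|\psi_1\|_{L^2}\le C\delta^{1/2},\qquad |\hat\psi_1(\lambda)|\le C/|\lambda|.$$
Pair with $F_n$ and take $\delta=N^{-1/101}$. ∎

## 3. The long wave

In this section $n$ ranges over $[N,L]$. The aim is the following description of $v$.

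**Proposition 5.** *There is a continuous complex function $\Theta$ on $[0,T]$, with $|\Theta|\lesssim N^{3-\kappa}$, for which the following holds. Put $B_n=(b/\alpha)\exp(\Theta/n^3)$. Then, for every $t_0\in[0,T]$,*
$$v_n(t)=e^{in^3t}B_n(t_0)-\tfrac16(Q^2)_n(t)+O(N^{-s-1-\kappa})\quad\text{in }\ell^2_nL^\infty(I). \tag{9}$$
*In particular, $|v_n(t)|\lesssim N^{-s-1/2}$.*

Write $F_n=O_*(X)$ if $\|e^{-in^3t}F_n\|_*=O(X)$ in $\ell_n^2$. By duality, we test against functions $h$ with frequencies in $[N,L]$ that are bounded in $Y^{0,100}$. We may discard the modulations of $h$ larger than $N^{1/2}$, at a cost $O(N^{-30})$. Note that $\|h\|_q\lesssim1$ for $q=2,4,6$.

Call $F_n$ *admissible* if
$$F_n=n^{-3}\nu(t)v_n+O_*(N^{-s-4}),$$
where $\nu=O(1)$ is continuous and independent of $n$ and $t_0$. Put $f_{\rm hi}=P_{>N/100}f$ and $f_{\rm lo}=f-f_{\rm hi}$.

### 3.1. The density

Split $\rho^\circ=\rho^\flat+\rho^\sharp$ by a Fourier cutoff, where $\rho^\flat$ is the part with $|\tau|\le|j|(N^2+j^2)/50$. We have $|n^3-(n-j)^3|\ge|j|(n^2+j^2)/6$. This gives the following fact.

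> **(♭)** Suppose that $\rho^\flat$, at frequency $j$, multiplies a function $f$, and that the output has frequency $n$ and modulation at most $N^2/100$. Then $f$ has modulation at least $|j|(N^2+j^2)/8$.

Differentiating $\rho_t=-2J_x$ and using $J_t=\frac12\rho_{xxx}-2(|u_x|^2)_x-\rho V_x$ gives
$$\rho_{tt}+\rho_{xxxx}=\Pi_{xx},\qquad \Pi=4|u_x|^2+\Pi_1,\qquad \Pi_1=\beta\rho^2+2\alpha\rho v-2\alpha\Gamma .$$
Thus, in the $\sharp$ region,
$$\hat\rho=\frac{j^2}{\tau^2-j^4}\hat\Pi,\qquad \Big|\frac{j^2}{\tau^2-j^4}\Big|\lesssim(N^2+j^2)^{-2}. \tag{10}$$

Consider $|u_x|^2$ in the $\sharp$ region with $|j|>N/200$. If its factors have frequencies $q_1,q_2$, then $\tau=-j(q_1+q_2)$ up to their modulations. So either $|q_1|,|q_2|\gtrsim N^2$, or one modulation is $\gtrsim N^3$. By (7), this part of $|u_x|^2$ has $L^2$ norm
$$O(N^{4-4k}+N^{-3})=O(N^{-s-1}). \tag{11}$$
Since $\Pi_1\in L^2H^s$, we conclude that
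$$\|\rho^\sharp\|_2\lesssim N^{-4},\qquad \|P_{>N/200}\partial_x^a\rho^\sharp\|_2\lesssim N^{a-s-4}\quad(a=0,1). \tag{12}$$

**Lemma 6.** *If $\ell=O(1)$ in $\mathcal C$, then*
$$(\ell v_{\rm hi})_n=\langle\ell\rangle v_n+O_*(N^{-s-1}),\qquad (\ell f_{\rm hi})_n=O_*(N^{-s-1})\quad\text{for }f=\rho,\ \rho_x,\ \Gamma.$$
*Consequently, $n^{-3}f_n$ is admissible whenever $f$ is a product of at most four factors from $v,\rho,\Gamma,\langle v^2\rangle,\rho^\circ_{\rm lo}$.*

*Proof.* If $\ell$ has frequency $j\ne0$, the resonance function for $\ell v_{\rm hi}$ has size $3|nj(n-j)|\gtrsim N^2$. One factor therefore has modulation $\gtrsim N^2$. Placing it in $L^2$ gains $N^{-1}$. Place the other factor and $h$ in $L^4\times L^4$ or in $L^\infty\times L^2$. This proves the first claim.

Next consider $\ell P_{>N/200}\rho_x$. The $\sharp$ part is covered by (12). For the $\flat$ part, (♭) and Hölder's inequality with exponents $2,4,4$ give $N^{-3/2}N^{1-k}=N^{-s-1}$. This argument holds for majorants, so it covers both $\rho_{\rm hi}$ and $(\rho_x)_{\rm hi}$.

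The Fourier transform of $\Gamma_{\rm hi}$ is majorized by $CN^{-1}|\hat v|*|\widehat{P_{>N/200}\rho_x}|$, up to an $L^2$ error
$$CN^{-1}\|P_{>N/200}v\|_2\|\rho_x\|_\infty\lesssim N^{-s-1}.$$
Absorb the majorant of $v$ into $\ell$, using Lemma 3, and apply the previous case.

Finally, a product of at most four low parts has no frequency $n$. By telescoping, $f_n$ is a sum of terms of the kinds just treated. ∎

### 3.2. A gauge transformation

Put
$$c=\frac1{3in},\qquad E=e^{cQ},\qquad [f]=(Ef)_n,\qquad z_n=[v].$$
The function $E$ depends on $n$. In estimates we always expand $E=\sum c^rQ^r/r!$ and absorb $(Nc)^r$ into $h$. All the resulting series converge, because $Q=O(1)$ in the algebras we use.

Let $\mu=\frac12\langle v^2\rangle+\gamma\rho^\circ$ and $\mathcal D=\mathcal A+v\partial_x$, so that $\mathcal Dv=\gamma\rho_x$. From (3),
$$\mathcal AE=\tfrac c2(3c\partial_x-1)(Ev^2)+c\mu E-\tfrac12c^3v^3E. \tag{13}$$
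The operator $3c\partial_x-1$ annihilates frequency $n$. Together with $\mathcal A(fg)=f\mathcal Ag+g\mathcal Af+3(f_xg_x)_x$, this gives
$$(\partial_t-in^3)[f]=\big[\mathcal Df+c\mu f-\tfrac32c^2v^2f_x-\tfrac12c^3v^3f\big],\qquad [f_x]=in[f]-c[vf]. \tag{14}$$
In particular,
$$(\partial_t-in^3)z_n=i\gamma n[\rho^\circ]-\tfrac c6[W],\qquad W=v^3-3\langle v^2\rangle v. \tag{15}$$
We remove the last term with two corrections. Set $R=\partial^{-1}(v^2)$ and
$$\zeta_n=z_n+\tfrac32c^3[Rv]-\tfrac32c^4[v^3].$$

**Lemma 7.** *Up to an admissible term,*
$$(\partial_t-in^3)\zeta_n=-\frac{i}{6n}|v_n|^2v_n+O_*(N^{-3s-3/2}).$$

*Proof.* **Step 1: the equation.** Direct computation gives
$$\begin{aligned}
\mathcal D(Rv)&=W_{xx}+3v(v_x^2)^\circ-\tfrac23v(v^3)^\circ+v^2(v^2)^\circ+2\gamma v\Gamma+\gamma R\rho_x,\\
\mathcal D(v^3)&=9(vv_x^2)_x-3v_x^3+3\gamma v^2\rho_x .
\end{aligned}$$
Also
$$[W_{xx}]=\tfrac1{9c^2}[W]-\tfrac13[vW]-c[vW_x],\qquad vW_x=\big(\tfrac34v^4-\tfrac32\langle v^2\rangle v^2\big)_x.$$
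Insert these identities in (14). The terms $[W]$ and $[vv_x^2]$ cancel, leaving
$$\begin{aligned}(\partial_t-in^3)\zeta_n={}&i\gamma n[\rho^\circ]+c^3\big[f_0+3\gamma v\Gamma+\tfrac32\gamma R\rho_x\big]\\&+\tfrac92c^4[v_x^3-\gamma v^2\rho_x]+\tfrac{27}2c^5[v^2v_x^2]+O_*(N^{-s-4}).\end{aligned}$$
Here $f_0$ is a linear combination of $v^4$, $\langle v^2\rangle v^2$, $\langle v^3\rangle v$ and $\langle v_x^2\rangle v$. The discarded terms have the form $O(N^{-4})[f]$ with $f\in L^2H^s$, or $O(N^{-5})[f]$ with $f\in L^2H^{s-1}$.

**Step 2: all terms except the first.** In $c^3[f_0+3\gamma v\Gamma]$ we may replace $E$ by $1$, with error $O_*(N^{-s-4})$. The result is admissible by Lemma 6.

The terms $c^3[R\rho_x]$ and $c^4[v^2\rho_x]$ are $O_*(N^{-s-4})$. For $(\rho_x)_{\rm hi}$ this follows from Lemma 6. For $(\rho_x)_{\rm lo}$, use $ER\in L^2H^{s+1}$ and $Ev^2\in L^2H^s$.

In $c^5[v^2v_x^2]$ and $c^4((E-1)v_x^3)_n$, some factor has frequency $\gtrsim N$. Place $h$ and each $v_x$ in $L^4$. By (7), both terms are $O_*(N^{-5}N^{1-s})$.

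It remains to treat $\frac92c^4(v_x^3)_n$. For $m_1+m_2+m_3=n$, the resonance function has size $3\prod|n-m_i|$. The resonant part of $(v_x^3)_n$ is
$$3in\langle v_x^2\rangle v_n-3in^3|v_n|^2v_n.$$
It yields an admissible term and the cubic term in the statement.

For the nonresonant part, place the factor of largest modulation in $L^2$, using $v\in Y^{s,1/2}$. Place the other two factors and $h$ in $L^6$, using (8). Note that $\sum(n-m_i)=2n$.

- If some $|m_i|\le N/2$, the resonance function is $\gtrsim N^2$. The contribution is $O(N^{-4}N^{-1}N^{1-s})=O(N^{-s-4})$.
- Otherwise it is $\gtrsim N$ and all three frequencies are large. The contribution is $O(N^{-4}N^{-1/2}N^{3-3s})=O(N^{-3s-3/2})$.

**Step 3: $n[\rho^\circ]$ is admissible.** We treat its three parts in turn.

*(i) The part $\rho^\sharp$.* By (12) and $\|P_{>N/2}Q^r\|_\infty\le O(1)^rN^{-s}$, we have $n((E-1)\rho^\sharp)_n=O_*(N^{-s-4})$. On the support of $\hat h$ we have $\tau=n^3+O(N^{1/2})$. Hence (10) and (11) give
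$$n\rho_n^\sharp=n^{-3}(\Pi_1)_n+O_*(N^{-s-4}),$$
which is admissible by Lemma 6.

*(ii) The part $\rho^\flat_{\rm hi}$.* By (♭), $E$ has modulation $\gtrsim N^3$, so its constant term does not contribute. At such modulations $Q$ is $O(N^{-9/2})$ in $L^2$, because $\mathcal AQ\in Y^{0,1/2}$. Higher powers of $Q$ gain $N^{-3}$, because $\mathcal A(Q^r)\in L^2$. Since $\|\rho_{\rm hi}\|_\infty\lesssim N^{-s}$, the contribution is $O(N^{-s-4})$. This estimate uses only $\|h\|_2$, and it allows modulations of $h$ up to $N^2/100$.

*(iii) The part $\rho^\flat_{\rm lo}$.* Let its frequency be $(j,\tau)$, put $m=n-j$, and let $\lambda$ be the modulation of $h$. Then $E$ has modulation $D=n^3-m^3-\tau+\lambda$, and
$$|D|\gtrsim N^2|j|,\qquad \frac jD=\frac1{3n^2}+O\Big(\frac{|j|}{N^3}+\frac{|\tau|+|\lambda|}{N^4|j|}\Big). \tag{16}$$
Substitute $\hat E=\widehat{\mathcal AE}/(iD)$. By (13),
$$(\mathcal AE)_m=-\frac{cj}{2n}(Ev^2)_m+c\gamma(E\rho^\circ)_m+\tfrac c2\langle v^2\rangle E_m-\tfrac12c^3(Ev^3)_m .$$

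The last two terms are $O(N^{-s-3})$ in $L^2$. Since $|n/D|\lesssim N^{-1}$, they are acceptable.

The second term carries the multiplier $nc/D=O(N^{-2})$. In it, $E\rho^\circ$ is evaluated in the $\sharp$ region, at time frequency $\gtrsim N^3$ and spatial frequency $m\sim n$. There $\rho$ is $O(N^{-s-4})$ by (12). Also $(E-1)\rho^\circ$ is $O(N^{-1}N^{-3}N^{2-s})$, because $\partial_t(Q^r\rho^\circ)\in L^2H^{s-2}$. So this term contributes $O(N^{-s-4})$.

In the first term we use (16). The error is $O_*(N^{-s-4})$, since $\rho_x$ and $\partial^{-1}\rho_t=-2J^\circ$ are bounded in $\|\cdot\|_\infty$. With the same error we may replace $E$ by $1$ and, by (12), $\rho^\flat_{\rm lo}$ by $\rho^\circ_{\rm lo}$. What remains is a constant times $n^{-3}(\rho^\circ_{\rm lo}v^2)_n$, which is admissible by Lemma 6. ∎

### 3.3. Proof of Proposition 5

Since $c(Qv)_n=\frac16(Q^2)_n$, the $\mathbb A^s$ bounds give
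$$z_n=v_n+\tfrac16(Q^2)_n+O(N^{-s-2}),\qquad \zeta_n=z_n+O(N^{-s-3})\qquad\text{in }\ell^2L^\infty(I). \tag{17}$$
In the same norm, $(Q^2)_n=O(N^{-s-1})$. The last term in (5) was chosen so that $z_n(0)=b/\alpha+O(N^{-s-2})$ in $\ell^2$.

We apply Lemma 4 to $F_n=\partial_t(e^{-in^3t}z_n)$, with $M=N^2/100$ and $X=N^{-s-1}$. Its three hypotheses hold for the following reasons.

- The weak norm is $O(N^{-s-3})$, by Lemma 7 and (17).
- At modulations at most $M$, the right side of (15) is $O(N^{-s-1})$ in $L^2$. This is immediate for $c[W]$ and $n[\rho^\circ_{\rm lo}]$. For $\rho_{\rm hi}$ it follows from (12) and Step 3(ii).
- The right side of (15) is $O(N^{1-k})$ in $\mathbb A^0$, and $N^{1-k}/M\lesssim N^{-s-3/2}$.

Define $Z_n=\eta*(e^{-in^3t}\zeta_n)$. Lemma 4 and (17) give
$$e^{-in^3t}z_n(t)=Z_n(t_0)+O(N^{-s-1-\kappa})\quad\text{in }\ell^2L^\infty(I). \tag{18}$$
In particular, $e^{-in^3t}v_n(t)=Z_n(t_0)+O(N^{-s-1})$.

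As long as $\sup_n|Z_n|\le N^{-s-1/2}$, the cubic term in Lemma 7 is therefore $O(N^{-3s-2})$ in $\ell^2$. Averaging that lemma against $\eta$ yields
$$Z_n'=n^{-3}(\eta*\nu)Z_n+O(N^{-s-4}+N^{-3s-3/2})\quad\text{in }\ell^2.$$
Put $\Theta(t)=\int_0^t\eta*\nu$. Then $|\Theta|\lesssim T\lesssim N^{3-\kappa}$. The choice of $\kappa$ gives
$$T(N^{-s-4}+N^{-3s-3/2})\lesssim N^{-s-1-\kappa}.$$
Hence $Z_n=B_n+O(N^{-s-1-\kappa})$ in $\ell^2$. This improves the assumed bound on $\sup_n|Z_n|$, so by continuity it holds on all of $[0,T]$. Together with (17) and (18), it proves (9). ∎

## 4. The short wave

Put $U_p=e^{ip^2t}u_p$ and
$$\Lambda_0=\{p_n:4N\le n\le L/4\},\qquad \Lambda_1=\{p_n-3:3N\le n\le L/3\}.$$
The second set is needed because of a four-wave resonance. In this section $p\in\Lambda_0\cup\Lambda_1$, so $|p|\ge\frac92N^2$.

The notation $F_p=O_*(X)$ now means $\|e^{ip^2t}F_p\|_*=O(X)$ in $\ell^2_p$. The test function $g$ is bounded in $X^{0,100}$, and we again truncate its modulation at $N^{1/2}$.

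Write $u^+=P_{>N^2}u$ and $u^-=u-u^+$. By (7), at modulations at least $M$,
$$u\text{ is }O(M^{-1})\text{ in }L^2,\qquad u^+\text{ is }O(N^{1-2k}M^{-1})\text{ in }L^2. \tag{19}$$
In each estimate below, the factor with large modulation is placed in $L^2$. The other factors and $g$ are placed in $L^4$, $L^\infty$ or $L^2$ according to (7).

### 4.1. Removing the background

**Lemma 8.** *Let $v_{\rm mid}$ be the part of $v$ with $N\le|j|\le L$. Then*
$$(\mathcal Su)_p=\alpha(v_{\rm mid}u)_p+O_*(N^{-2k-3}).$$
*Moreover, with $\ell^2$ norms taken over $4N^2\le|q|\le L^2$,*
$$\|(1+|\lambda|)\hat U_q\|_{\ell^2L^2(|\lambda|\le N^4)}\lesssim N^{-2k},\qquad \|(1+|\lambda|)\hat U_q\|_{\ell^2L^2}\lesssim N^{1-2k}. \tag{20}$$

*Proof.* **Step 1: frequencies $|j|>L$ of $v$.** Here $|\Phi(p,j)|\gtrsim|j|^3$, so $v$ or $u$ has modulation $\gtrsim|j|^3$.

For $L<|j|\le N^2$, the two cases contribute $O(N^{-s-2}N^{-2k})$ and $O(N^{-2k-2}N^{-s})$. For $|j|>N^2$, they contribute $O(N^{-2s-4})$ and $O(N^{-6}N^{1-2s})$. All four bounds are $O(N^{-2k-3})$.

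The last two bounds use only $\|g\|_2$. They remain valid for output frequencies $|q|\le L^2$ and output modulations up to $N^4$. The rest of $Vu$ is $O(N^{-2k})$ in $L^2$ at frequencies $|q|\ge4N^2$. This proves the first part of (20). The second part follows from (7).

**Step 2: the cubic term.** Terms with at least two factors $u^+$ or $\overline{u^+}$ are $O_*(N^{-4k})$, and $4k>2k+3$. Terms with no such factor do not reach frequency $p$.

For a cubic interaction with $p=q_1-q_2+q_3$, the resonance function has size $2|p-q_1||p-q_3|$. For $(u^-)^2\overline{u^+}$ it is $\gtrsim N^4$, and (19) gives $O_*(N^{-2k-3})$.

For $(P_{\ge N}|u^-|^2)u^+$ it is $\gtrsim N^3$, and one factor $u^-$ has frequency at least $N/2$. So (19) gives $O_*(N^{-2k-3}+N^{-2k-2-s})$.

It remains to prove that $(Fu)_p=O_*(N^{-2k-3})$, where
$$F=P_{<N}(\alpha v+2\beta\rho^\circ).$$

**Step 3: a normal form.** Put $G=\partial^{-1}F$. The part of $F$ with $|\tau|>2N^2|j|$ is $O(N^{-3})$ in $L^2$. This follows from $\mathcal AQ\in Y^{0,1/2}$ for $v$, and from (12) for $\rho$. That part is therefore acceptable.

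For the other part, substitute $\mathcal Su=Vu$. If $\lambda$ is the modulation of $g$, this replaces $\hat u$ by $\widehat{Vu}$ times
$$\frac1{j(2p-j)+\tau-\lambda}=\frac1{2pj}+O\Big(N^{-4}\Big(1+\frac{|\tau|+|\lambda|}{j^2}\Big)\Big).$$
The function with transform $(1+|\tau|/j^2)|\hat F|$ is $O(1)$ in $L^4$, because $v_x$, $\mathcal AQ$ and $J$ are. The factor $|\lambda|$ is absorbed by $g$. Also $\|P_{>N^2}(Vu)\|_q\lesssim N^{-2s}$ for $q=2,4$. Thus the error is $O(N^{-2s-4})$. Restoring the removed part of $F$ in the main term costs $O(N^{-2s-5})$. We obtain
$$(Fu)_p=\frac i{2p}(GVu)_p+O_*(N^{-2k-3}).$$

**Step 4: $(GVu)_p=O_*(N^{-2k-1})$.** Up to $O_*(N^{-4k})$, this is the $p$-th coefficient of
$$\ell u^++\beta G(u^-)^2\,\overline{u^+}+\alpha Gvu^-,\qquad \ell=G(\alpha v+2\beta\rho^\circ).$$
The essential cancellation is $\langle\ell\rangle=\langle GG_x\rangle=0$.

The coefficients $\ell$ and $G(u^-)^2$ lie in $\mathcal C$. Their frequencies $|j|\ge N$ contribute $O(N^{-s-2k})$. For $|j|<N$, the resonance function is $\Phi(p,j)$ with $j\ne0$ in the first term, and $p^2+(p-j)^2+j^3$ in the second. Both have size $\gtrsim N^2$. The $Y^{0,1/2}$ bound on the coefficient, or (19), then gives $O(N^{-2k-1})$.

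In the third term $v$ has frequency at least $3N^2$, so one of $G,v,u^-$ has modulation $\gtrsim N^6$. This gives $O(N^{-2s-3})$, which suffices. ∎

### 4.2. The resonant chain

The next estimate is a counting argument of the kind used in [1]. Because $\Lambda_0$ and $\Lambda_1$ are sparse, it gives an $\ell^1$ bound.

**Lemma 9.** *Let $f$ have frequencies $0<|j|\le L$, and let $y=\sum Y_q(t)e^{i(qx-q^2t)}$. Then*
$$\sum_{p\in\Lambda_0\cup\Lambda_1}\|e^{ip^2t}(fy)_p\|_*\lesssim\|f\|_2\int\|\hat Y(\lambda)\|_{\ell^2}\,d\lambda .$$
*The same bound holds if the interaction is restricted to any set of frequencies.*

*Proof.* Test functions satisfy $|\hat\psi|\le Cm$, where $m(\lambda)=(1+|\lambda|)^{-100}$. The left side is therefore at most
$$C\int\sum_{p,j}|\hat Y_{p-j}(\lambda)|\,(m*|\hat f_j|)\big(-\lambda-j(2p-j)\big)\,d\lambda .$$
Apply Cauchy–Schwarz in $(p,j)$. Each $q$ equals $p-j$ for at most $CK$ pairs, since each $\Lambda_i$ is $N$-separated. For fixed $j$, the points $j(2p-j)$ are distinct integers. So the squares of the second factor sum over $p$ to at most $C\|\hat f_j\|_{L^2}^2$. ∎

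Define
$$a_n=\eta*U_{p_n},\qquad d_n=\eta*U_{p_n-3},\qquad \Delta=N^{-2k-s-1}.$$
Let $H(t)$ be the Hermitian Jacobi matrix
$$(Ha)_n=\alpha\big(\overline{B_n}\,a_{n-1}+B_{n+1}a_{n+1}\big).$$

**Proposition 10.** *For $4N\le n\le L/4$ and $0\le t\le T$,*
$$|ia_n'-(Ha)_n|\lesssim N^{-s-3/2}(|d_{n-1}|+|d_{n+1}|)+r_n,\qquad \sum_nr_n\lesssim\Delta N^{-\kappa}, \tag{21}$$
*with $r_n\ge0$. Moreover,*
$$\sum_{3N\le n\le L/3}\ \sup_{[0,T]}|d_n|\lesssim N^{1/2-2k}, \tag{22}$$
*and $a_n(0)=u_{p_n}(0)+O(N^{-2k-\kappa})$ in $\ell^2$.*

*Proof.* We measure errors in the norm $\sum_p\|e^{ip^2t}\,\cdot\,\|_*$. In this norm the error in Lemma 8 is $O(N^{-2k-5/2})=O(\Delta N^{-\kappa})$. By (20),
$$\int\|\hat U(\lambda)\|_{\ell^2}\,d\lambda\lesssim N^{-2k},\qquad \int_{|\lambda|\ge N/4}\|\hat U(\lambda)\|_{\ell^2}\,d\lambda\lesssim N^{-2k-1/2}. \tag{23}$$
Insert (9) into $v_{\rm mid}$, with $B_{-n}=\overline{B_n}$. By Lemma 9, its remainder contributes $O(\Delta N^{-\kappa})$ and its $Q^2$ term contributes $O(\Delta)$.

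*Three-wave terms.* The free wave in (9) contributes
$$\alpha\sum_jB_j(t_0)e^{i\Phi(p,j)t}U_{p-j}$$
to $iU_p'$. Here $|\Phi|\lesssim N^3$. If $\Phi\ne0$, (20) gives $\|e^{i\Phi t}U_q\|_*\le D_q/|\Phi|$ for a sequence with $\|D\|_{\ell^2}\lesssim N^{-2k}$. By Cauchy–Schwarz, the nonresonant terms total
$$O\Big(N^{-s-1/2-2k}\Big(\sum_{\Phi\ne0}\Phi(p,j)^{-2}\Big)^{1/2}\Big).$$

On $\Lambda_0$, formula (2) bounds the inner sum by $O(N^{-3})$, so the total is $O(\Delta/N)$. The resonant indices $j=-n$ and $j=n+1$ give exactly the matrix $H(t_0)$.

On $\Lambda_1$ we have $\Phi=j\big((j-n-1)(j+n)-6\big)$, which never vanishes. The inner sum is $O(N^{-1})$, and the total is $O(\Delta)$.

It follows that $\sum_{p\in\Lambda_1}\|U_p'\|_*\lesssim\Delta$, and hence $\sum_n|d_n'|\lesssim\Delta$. Both $\sum_n|d_n(0)|$ and $T\Delta$ are $O(N^{1/2-2k})$. This proves (22).

These estimates also give $\|U_p'\|_*=O(N^{-2k-1})$ in $\ell^2(\Lambda_0\cup\Lambda_1)$. Lemma 4 with $M=N^4$, together with (20), now yields
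$$U_p(t)=(\eta*U_p)(t_0)+O(N^{-2k-\kappa})\quad\text{in }\ell^2L^\infty(I). \tag{24}$$
This proves the assertion about $a_n(0)$.

*Four-wave terms.* On $\Lambda_0$ we need to treat $Q^2$ more precisely. For $N\le|j|\le L$,
$$(Q^2)_j=2\sum_{0<|l|\le N^{1/4}}Q_lQ_{j-l}+O(N^{-s-5/4})\quad\text{in }\ell^2L^2.$$
The error is acceptable by Lemma 9. The term indexed by $(j,l)$ has resonance function
$$j(2p_n-j)+(j-l)^3+l^3=\frac j4\Big((2j-3l-1)^2-(2n+1)^2+3l(l-2)\Big).$$
This is an integer multiple of $j$.

If it is nonzero, one of $Q_l$, $Q_{j-l}$, $u$ has modulation at least $N/4$. We then gain $N^{-1/2}$ in Lemma 9, either from $Q\in Y^{s+1,1/2}\cap\mathbb A^{s+1}$ or from (23).

If it is zero, the two squares must be equal, because $|3l(l-2)|<n$. Hence $l=2$ and $j\in\{n+4,\,3-n\}$, which means that $p_n-j=p_{n\pm1}-3$. By Proposition 5, $|Q_2Q_{j-2}|\lesssim N^{-s-3/2}$. These terms are thus bounded pointwise by
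$$O(N^{-s-3/2})\big(|U_{p_{n-1}-3}|+|U_{p_{n+1}-3}|\big).$$
By (24), replacing $U_{p_{n\pm1}-3}$ by $d_{n\pm1}(t_0)$ costs $O(\Delta N^{-\kappa})$ in $\ell^1$. Testing the equation for $U_{p_n}$ against $\eta(t_0-t)$ gives (21). ∎

## 5. Transport along the chain

We construct a travelling approximate solution of $i\phi'=H\phi$ and pair it with $a$. In this section $x=n/N$ and $\tau=2bt/N$, so $0\le\tau\le K/5-5$.

By Proposition 5,
$$\alpha B_n(t)=b\,y(x,\tau)e^{i\vartheta(x,\tau)},\qquad \log y+i\vartheta=\frac{\Theta(t)}{N^3x^3}\quad(x\ge1).$$
Extend the last expression to $x\in\mathbb R$ with a fixed smooth cutoff. Then $y-1$, $\vartheta$ and their first three $x$-derivatives are $O(N^{-\kappa})=O(\omega^2)$.

**The phase.** Solve
$$S_\tau+y\sin(S_x+\vartheta)=0,\qquad S(x,0)=0,$$
by characteristics. For the Hamiltonian $y\sin(\xi+\vartheta)$, characteristics starting at $\xi=0$ satisfy $\xi=O(\omega^2)$ for $\tau\le K$. Along them, all second derivatives of the Hamiltonian in $(x,\xi)$ are $O(\omega^2)$. The linearized flow is therefore $\mathrm{Id}+O(\omega^2)$, and the characteristics do not cross. So $S$ exists on the whole interval, with
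$$|S_x|+|S_{xx}|\lesssim\omega^2 .$$

**The packet.** Put
$$f(x,\tau)=\eta\Big(\frac{x-5-\tau}\omega\Big),\qquad \psi_n=fe^{iNS},\qquad \phi_n=(-i)^n\psi_n .$$
Then $\phi(0)=\phi^0$, and $\phi(t)$ is supported well inside $[4N,L/4]$. The norm $\|\phi(t)\|_{\ell^2}$ is comparable to $(\omega N)^{1/2}$, with constants independent of $K$.

The equation $i\phi'=H\phi$ reads $\psi_n'=\alpha(\overline{B_n}\psi_{n-1}-B_{n+1}\psi_{n+1})$. By Taylor's formula, the right side equals
$$-2be^{iNS}\Big(iy\sin(S_x+\vartheta)f+\frac{y\cos(S_x+\vartheta)}Nf_x+O\Big(\frac{\omega^2}N+\frac1{\omega^2N^2}\Big)\Big).$$
The left side is exactly
$$-2be^{iNS}\Big(iy\sin(S_x+\vartheta)f+\frac{f_x}N\Big).$$
Since $y\cos(S_x+\vartheta)=1+O(\omega^2)$ and $f_x=O(1/\omega)$, we obtain
$$\|i\phi'-H\phi\|_{\ell^2}\lesssim\frac bN\,\omega\,(\omega N)^{1/2}. \tag{25}$$

**The pairing.** Let $\mathcal P(t)=\sum_na_n\overline{\phi_n}$. Because $H$ is Hermitian,
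$$i\mathcal P'=\sum_n(ia'-Ha)_n\overline{\phi_n}-\sum_na_n\overline{(i\phi'-H\phi)_n}.$$
We integrate over $[0,T]$. There are three contributions.

1. We have $\|a\|_{\ell^2}\lesssim N^{-2k}$ and $Tb/N\le K$. So (25) contributes $O(\omega^{3/2}N^{1/2-2k})$.
2. The terms $r_n$ in (21) contribute $O(T\Delta N^{-\kappa})=O(\omega^2N^{1/2-2k})$.
3. Each site lies in the support of $\phi$ for a time at most $\omega N/b\lesssim\omega N^{s+3/2}$. By (22), the terms $d_{n\pm1}$ contribute $O(\omega N^{1/2-2k})$.

The third estimate is the reason for using a narrow packet: it leaves each site before the four-wave resonance can act. Altogether,
$$|\mathcal P(T)-\mathcal P(0)|\lesssim\omega N^{1/2-2k}.$$

From here on, $c_1,c_2,C_1$ are positive constants independent of $K$. By (5) and the last assertion of Proposition 10,
$$|\mathcal P(0)|\ge c_1K^{-1}\omega^{1/2}N^{1/2-2k}.$$
Since $\omega^{1/2}=K^{-A\kappa/4}$, our choice of $A$ gives $|\mathcal P(T)|\ge\frac12|\mathcal P(0)|$. The packet $\phi(T)$ is supported in $L/6\le n\le L/4$, so Cauchy–Schwarz gives
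$$\Big(\sum_{L/6\le n\le L/4}|a_n(T)|^2\Big)^{1/2}\ge c_2K^{-1}N^{-2k}.$$

On the other hand, $|p_n|\ge L^2/72$ for these $n$. By (4) and (6), the left side is at most
$$C_1KL^{-2k}=C_1K^{1-2k}N^{-2k}.$$
Since $k>1$, these two bounds are incompatible for large $K$. Hence (6) is false. This proves Theorem 2, and with it Theorem 1. ∎
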